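\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}
\theoremstyle{definition}
\newtheorem{Def}{\bf Definition}[section]
\newtheorem*{pf}{\sc Proof}
\numberwithin{equation}{section}

\newcommand{\re}{{\mathbb R}}
\newcommand{\rth}{{\mathbb R^3}}
\newcommand{\co}{{\mathbb C}}
\newcommand{\ve}{\varepsilon}
\newcommand{\po}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Per}{\operatorname{Per}}

\title{Bounded harmonic functions on properly embedded minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Write $\PP$ for the class of connected properly embedded minimal surfaces in $\rth$. By the halfspace theorem of Hoffman and Meeks \cite{hm}, a coordinate function which is positive on an $M\in\PP$ is constant. In the 1980s Sullivan asked whether the same holds for every positive harmonic function on $M$. Collin, Kusner, Meeks and Rosenberg record the question at the end of \cite{ckmr}, and the affirmative answer is known as the Liouville conjecture of Meeks and Sullivan (see \cite{mp}). The weak form of the conjecture asks only that \emph{bounded} harmonic functions be constant. Equivalently, Brownian motion on $M$ should eventually forget where it started.

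Much evidence pointed this way. It is proved in \cite{ckmr} that the part of a properly immersed minimal surface in a halfspace is parabolic, and that an $M\in\PP$ with two limit ends is recurrent. Meeks, P\'erez and Ros \cite{mpr} proved the conjecture for doubly and triply periodic surfaces. It holds under quadratic area growth, and for disks with this growth Colding and Minicozzi \cite{cm} recently proved a stronger statement. Neel \cite{neel} proved the weak form for every $M\in\PP$ of bounded curvature by coupling Brownian motions. In the other direction, \cite{ckmr} contains a properly \emph{immersed} minimal surface with nonconstant bounded harmonic functions, namely a double cover of a triply periodic surface.

In this paper we show that even the weak form of the conjecture is false.

\begin{thm}\label{main}
There is a connected properly embedded minimal surface $M\subset\rth$ which has nonconstant bounded harmonic functions. In fact, each coordinate function of $M$ is a locally uniform limit of bounded harmonic functions, and so the bounded harmonic functions separate the points of $M$.
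\end{thm}

Such surfaces are dense.

\begin{thm}\label{dense}
Every properly embedded minimal surface in $\rth$ is a smooth limit on compact sets, with multiplicity one, of surfaces as in Theorem \ref{main}.
\end{thm}

By Neel's theorem these surfaces have unbounded curvature. Our construction does not control their area growth or their number of ends.

The idea is the following. Suppose that finitely many minimal surfaces cross one another, and that each is counted with far greater multiplicity than those before it. A Brownian path on their union stays on one surface until it meets a heavier one. We take the surfaces to be graphs of small Jacobi fields over a single surface $N$, with the heavier graphs nearer to $N$. A path caught by these graphs shadows a Brownian path on $N$, and with high probability its distance to $N$ changes by a bounded factor while it crosses a given ball. The order of magnitude of this distance therefore serves as a memory. We arrange that paths leaving a smaller ball through different places are caught at very different distances from $N$, and we repeat this in larger and larger balls.

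Two general results turn this idea into a smooth embedded surface. Theorem \ref{desing} replaces a transverse double curve by a Scherk tower. Such constructions go back to Traizet \cite{tr} and Kapouleas \cite{ka1}, and Theorem \ref{desing} is a version of a general theorem announced by Kapouleas \cite[Theorem 3.1]{ka2}. We know of no published proof, so we give one. Theorem \ref{extend} is an approximation theorem of Runge type which preserves embeddedness. These results occupy Sections 2 and 3. In Section 4 we show that embedded surfaces can imitate the motion just described, and in Section 5 we construct the examples.

\section{Desingularization of double curves}

Let $B_R$ be the open ball of radius $R$ about the origin. A \emph{surface in} a ball $B$ is a minimal surface, possibly disconnected, which is properly immersed in a slightly larger concentric ball. We shrink the larger ball whenever convenient. We write normal fields as functions, using a local unit normal $\nu$, and $L=\Delta+|A|^2$ is the linearization of the mean curvature $H$. Dirichlet eigenvalues are strictly monotone in the domain, so we can cut a surface in $B$ along a sphere just outside $B$ in such a way that the Dirichlet problem for $L$ is uniquely solvable. We call the resulting compact piece \emph{nondegenerate}.

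\begin{lem}\label{flex}
Let $X$ be a surface in $B$.
\begin{itemize}
\item[(a)] On a finite union $E$ of disjoint compact arcs and points of $X$, every continuous normal field is a uniform limit of Jacobi fields of $X$.
\item[(b)] Every Jacobi field is the initial velocity of a smooth family of minimal graphs over $X$.
\item[(c)] Two disjoint compact subdomains of $X$ can be made transverse by an arbitrarily small minimal perturbation.
\end{itemize}
\end{lem}

\begin{pf}
Part (a) is the duality argument of Lax and Malgrange. Take nondegenerate pieces $X'\subset X''$ containing $E$. If a measure on $E$ annihilates the Jacobi fields of $X'$, then its Green potential in $X''$ vanishes outside $X'$. By unique continuation it vanishes off $E$. The potential is integrable, so the measure is zero. For (b), the implicit function theorem parametrizes the minimal graphs near $X'$ by their boundary values. Part (c) follows from (a) for pairs of points, (b), and parametric transversality. \qed
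\end{pf}

Write points of $\rth$ as $x=(y,z)\in\re^2\times\re$. For $0<\alpha<\pi/2$, Scherk's surface $\Sigma=\Sigma_\alpha$ is
\begin{equation}\label{scherk}
\cos^2\!\alpha\,\cosh\frac{y_1}{\cos\alpha}-\sin^2\!\alpha\,\cosh\frac{y_2}{\sin\alpha}=\cos z .
\end{equation}
It is embedded and invariant under $T\colon z\mapsto z+2\pi$. Its four wings are asymptotic to vertical halfplanes with directions $(\pm\cos\alpha,\pm\sin\alpha)$.

\begin{thm}\label{desing}
Let $X$ be a surface in $B$. Suppose that two sheets of $X$, one of them orientable, cross transversally along an embedded curve $\gamma$, which is closed or is an arc with endpoints outside $\ov B$. Then there is a sequence of surfaces in $B$ in which these two sheets are replaced near $\gamma$ by an embedded tower, and which converges smoothly to $X$ elsewhere.
\end{thm}

By a \emph{tower} we mean the following. Near a point of $\gamma$ where the sheets make the angle $2\alpha$, suitable dilations of the surfaces converge to a copy of $\Sigma_\alpha$. Beyond a large fixed number of periods from $\gamma$, the four wings are graphs of small gradient over the sheets.

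We first collect some facts about $\Sigma$. The Gauss map identifies $\Sigma/T$ conformally with the sphere minus four points on the equator, and it maps each piece $\{k\pi<z<(k+1)\pi\}$ onto a hemisphere. As in Montiel and Ros \cite{mr}, it turns $L$ into a multiple of $\Delta_{S^2}+2$. Let $\rho$ be the horizontal coordinate along a wing, and let $\chi$ be a cutoff supported on the wings and equal to $1$ for large $\rho$. Let $\E$ be the space of smooth functions on $\Sigma/T$ which, with all their derivatives, are $O(e^{-\beta\rho})$ for every $\beta<1$. For $g\in\E$ put
$$
F(g)=\int_{\Sigma/T}g\,\nu\ \in\rth .
$$
If $b_k$ is a constant on the $k$th wing and $\nu^k$ is the limit normal there, then
\begin{equation}\label{forces}
F\big(L(\chi\rho\, b)\big)=2\pi\sum_k b_k\nu^k,\qquad F(\nabla x_i\cdot\nabla\nu_j)=0 .
\end{equation}
The first identity is Green's formula. The second holds because the integrand is odd under $x\mapsto-x$. We also use the Jacobi field $Y=x\cdot\nu$ and the function $Q=z\,y\cdot\nu+\frac12z^2\nu_3$, for which
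$$
LQ=2\nabla z\cdot\nabla(y\cdot\nu)+|\nabla z|^2\nu_3\in\E .
$$

\begin{lem}\label{cell}
\begin{itemize}
\item[(a)] If $g\in\E$, then $Lv=g$ has a solution $v\in\E+\chi b$, with $b$ constant on each wing, if and only if $F(g)=0$.
\item[(b)] The number $\kappa=F_3(LQ)/2\pi$ is not zero.
\item[(c)] Let $w$ be a Jacobi field on $\Sigma$. Suppose that in each ball of radius $r\ge1$ centered on the axis, $|w-a\cdot\nu|\le Cr^{1/2}$ for some $a\in\rth$. Then $w=a\cdot\nu$ for a fixed $a$.
\end{itemize}
\end{lem}

\begin{pf}
Part (a) is the Fredholm alternative for $\Delta_{S^2}+2$, followed by separation of variables on the wings. The kernel has constant dimension, so $v$ can be taken to depend smoothly on $\alpha$ and $g$.

Since $Q\circ T-Q=2\pi Y+2\pi^2\nu_3$, Green's formula gives $\kappa=\int(\nu_3\po_nY-Y\po_n\nu_3)$ over any level of $z$. On each of the levels $z=0$ and $z=\pi$ we have $\nu_3=0$, and $\po_n\nu_3$ has a fixed sign. There $Y$ is a positive multiple of $\cos^2\!\alpha\,\xi\sinh\xi-\sin^2\!\alpha\,\eta\sinh\eta$, where $\xi$ and $\eta$ are the arguments of $\cosh$ in \eqref{scherk}. If $\alpha\le\pi/4$, then on $z=0$ we have $\cos^2\!\alpha\cosh\xi>\sin^2\!\alpha\cosh\eta$, hence $|\xi|>|\eta|$ and $Y>0$. If $\alpha\ge\pi/4$, then likewise $Y<0$ on $z=\pi$. This proves (b).

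For (c), first let $w$ be a bounded complex Jacobi field with $w\circ T=\lambda w$ and $|\lambda|=1$. Integration by parts shows that $w$ has finite energy on one period, and that $\int|\nabla w|^2-|A|^2|w|^2=0$ there. On a hemisphere the solutions of $\Delta w+2w=0$ are spanned by
$$
e^{in\varphi}\tan^{|n|}(\vartheta/2)\,(|n|+\cos\vartheta),\qquad n\in\mathbb Z,
$$
and on these the quadratic form has the value $2\pi|n|(n^2-1)$. So only $|n|\le1$ occurs, and $w=a\cdot\nu$ by unique continuation.

Next consider the isometry $w\mapsto w\circ T$ of the Banach space of bounded complex Jacobi fields. Each point $\lambda$ of its spectrum is an approximate eigenvalue. On the wings the gradient estimate gives $|w\circ T-w|\le C\sup|w|/\rho$. Hence if $\lambda\ne1$, approximate eigenvectors come close to their suprema at bounded distance from the axis. Translating and passing to a limit, we get an eigenvector, which we have just excluded. By a theorem of Gelfand, an invertible isometry with spectrum $\{1\}$ is the identity. So every bounded Jacobi field is of the form $a\cdot\nu$.

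Finally let $w$ be as in (c). Comparing nested balls gives $|w|\le C(1+|x|)^{1/2}$. The hypothesis and the gradient estimate on the wings show that $w\circ T-w$ is bounded. It is therefore some $a\cdot\nu$, and $a=0$ because $w$ grows sublinearly. Thus $w$ is defined on the punctured sphere. It grows more slowly than a logarithm at the punctures, so these are removable. \qed
\end{pf}

We now build approximate solutions. Let $s$ be arclength on $\gamma$ and let $2\alpha(s)$ be the angle between the sheets. Both sheets are two-sided along $\gamma$. Choose coordinates $\Psi(y,s)$ on a tube about $\gamma$, with $d\Psi$ isometric along $\gamma$, in which the sheets are given by $y\in\re(\cos\alpha(s),\pm\sin\alpha(s))$. Consider the three-manifold of pairs $(s,q)$ with $q=(y,z)\in\Sigma_{\alpha(s)}/T$. Given a positive function $p(s)$, a phase $t$ and a small $\ve>0$, take in it the surface
\begin{equation}\label{phase}
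z=t+\ve^{-1}\int_0^s\frac{ds}{p},
\end{equation}
and map this surface to $\rth$ by $\Psi(\ve p\,y,s)$. If $\gamma$ is closed we require $\oint ds/p=2\pi$ and $1/\ve\in\mathbb N$. The wings are graphs of size $O(\ve)$ over the sheets. We cut these graphs off at a fixed distance from $\gamma$ and join them to the rest of $X$. Call the result the \emph{model}.

An \emph{inner} function is a function $g(\ve,s,q)$ which is smooth in $(\ve,s)$, up to $\ve=0$, with values in $\E$. An \emph{outer} function is a smooth function $f(\ve,\cdot)$ on the surface obtained by cutting the two sheets of $X$ along $\gamma$. On a wing it is evaluated at the point with coordinates $s$ and $r=\ve p\rho$. Neither depends on $t$. An \emph{approximate solution} $S$ is obtained by taking the normal graph of $\ve\chi u+\ve^2v$ over the model and then applying $\mathrm{id}+\ve\xi$ to the tower. Here $v$ is inner, $u$ is outer and vanishes on the cuts when $\ve=0$, and $\xi$ is a smooth vector field supported in the tube. We allow $p$ and $\xi$ to depend smoothly on $\ve$. For small $\ve$ the tower in $S$ is embedded.

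The tangent planes $ds=\ve p\,dz$ of \eqref{phase} depend smoothly on $\ve$. Hence the functions $\chi f+g$ are closed under products, under composition with smooth functions, and under differentiation along the model multiplied by $\ve$. It follows that $\ve H$ has this form. Its outer part is $\ve$ times the mean curvature of an $O(\ve)$ perturbation of $X$. At $\ve=0$ its inner part is the mean curvature of $p\Sigma_\alpha$, which is zero. We say that $S$ has \emph{order} $j$ if
\begin{equation}\label{order}
H=\ve^j\chi f+\ve^{j-1}g
\end{equation}
with $f$ outer and $g$ inner. Thus every approximate solution has order $1$.

Let $-\ve Z$ be the normal velocity of $S$ as $t$ varies. Changing $t$ slides the tower along $\gamma$ and does not move the outer part. So $Z$ is inner, and $Z=p\nu_3$ at $\ve=0$.

\begin{lem}\label{formal}
There are approximate solutions of every order.
\end{lem}

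\begin{pf}
Suppose that $S$ has order $j$. We must remove the values $f_0$ and $g_0$ of $f$ and $g$ at $\ve=0$. The following two moves preserve the order.

(i) Add $\ve^j\chi u+\ve^{j+1}v$ to the graph function, where $u=0$ on the cuts and $v\in\E+\chi b$. This adds $L_Xu$ to $f_0$, and $p^{-2}L_\Sigma(v+\chi\rho\,p\,\po_ru|_\gamma)$ to $g_0$.

(ii) Add $\ve^j\xi$ to the diffeomorphism. This adds $L_X(\xi\cdot\nu)$ to $f_0$, and $p^{-1}L_\Sigma\big((D\xi|_\gamma\,x)\cdot\nu\big)$ to $g_0$.

By \eqref{forces}, move (ii) does not change $F(g_0)$, and move (i) does not change $F_3(g_0)$. To remove $F_3(g_0)$ we vary $p$. For the model, $g_0$ is linear in $p'/p$, $\alpha'$ and the second derivatives of $\Psi$, and by scaling its coefficients do not depend on $p$. To find the coefficient of $p'/p$, take a straight tower with $\ve=1$ and $p=1+\eta s$. To first order in $\eta$ the point $(y,z)$ is displaced by $\eta(zy,\frac12z^2)$, whose normal part is $\eta Q$. So for every approximate solution, regarded as one of order $1$,
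$$
F_3(g_0)=2\pi\kappa\,p'/p+\mu(s),
$$
where $\mu$ depends only on $X$ and $\Psi$. For $j\ge2$ it follows that replacing $p$ by $p\exp(\ve^{j-1}h(s))$ preserves the order $j$ and adds $2\pi\kappa h'$ to $F_3(g_0)$.

Since $\kappa\neq0$, on an arc we can make $F_3(g_0)=0$, by the choice of $p$ if $j=1$ and of $h$ if $j\ge2$. On a closed curve we can make $F_3(g_0)=\lambda\kappa$ for some constant $\lambda$, and multiplying $p$ by a constant restores $\oint ds/p=2\pi$. The area of $S$ is then periodic in $t$, so
$$
0=\int_0^{2\pi}\!\!\int_S HZ\,dA\,dt=\ve^{j}\oint F_3(g_0)\,p^2\,ds+O(\ve^{j+1}).
$$
Hence $\lambda=0$.

Next choose $\tilde u$, continuous on $X$ and smooth up to each side of the cuts, such that $L_X\tilde u=-f_0$ and the normal derivative of $\tilde u$ has prescribed jumps across the two cuts. To do so, use Borel's lemma to find $u_0$ with these jumps for which $L_Xu_0+f_0$ is smooth, and then solve a Dirichlet problem on a nondegenerate piece. The normals of the two sheets span the plane normal to $\gamma$. We can therefore write $\tilde u=\xi\cdot\nu+u$ with $u=0$ on the cuts. For the same reason, by \eqref{forces}, we can choose the jumps so that moves (i) and (ii) with these $u$ and $\xi$ remove the horizontal part of $F(g_0)$. Now $f_0=0$ and $F(g_0)=0$, and Lemma \ref{cell}(a) provides a $v$ which removes $g_0$. \qed
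\end{pf}

Differentiating \eqref{order} gives $LZ=O(\ve^{j-2})$ and $L(a\cdot\nu)=O(\ve^{j-2})|a|$ on $S$. The next lemma says that $Z$ is the only obstruction to inverting $L$ with a polynomial loss. Its proof follows the compactness method of Avellaneda and Lin \cite{al}.

\begin{lem}\label{linear}
Let $S$ have order at least $20$. If $\gamma$ is closed, build $S$ from a nondegenerate piece of $X$, and suppose that $w=0$ on $\po S$ and $\int wZ=0$. If $\gamma$ is an arc, suppose that $w$ vanishes within a fixed distance of $\po S$. Then for small $\ve$ and all $t$,
$$
\sup|w|\le\ve^{-5}\|Lw\|_{L^2}.
$$
\end{lem}

\begin{pf}
Otherwise there is a sequence with $\ve\to0$, $\sup|w|=1$ and $\|Lw\|_{L^2}\le\ve^5$. Fix $R_0$ so that every ball of radius $R_0\ve$ centered on $\gamma$ contains a full period of the core of the tower. On such a ball $|a|\le C\sup|a\cdot\nu|$. For $x\in\gamma$ and $r\ge R_0\ve$, up to the radius of the tube, let
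$$
\omega(x,r)=\inf_{a\in\rth}\ \sup|w-a\cdot\nu|,
$$
with the supremum taken over the part of the tower within distance $r$ of $x$.

\smallskip
\emph{Step 1: limits.} Dilating $S$ by $1/r\ge1$ gives a surface of the same form, with $\delta=\ve/r$ in place of $\ve$ and with data bounded in every $C^k$. Suppose that $\delta\to0$. The surfaces converge either to $X$ or to two planes. Suppose that they carry locally bounded fields $w$, with $\|Lw\|_{L^2}=o(\delta)$ locally, which satisfy $\omega(x,r')\le Cr'^{1/2}$. After passing to a subsequence, $w$ converges off $\gamma$ to a Jacobi field $w_\infty$. By the usual comparison of nested balls, the best vectors at the smallest scale converge locally uniformly to a continuous function $a(s)$, and $w_\infty$ has boundary values $a\cdot\nu$ on each wing. We claim:
\begin{itemize}
\item[(1)] $w_\infty$ is a Jacobi field across $\gamma$ on each sheet;
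\item[(2)] if $w_\infty=0$, then $a=c(s)\,p\,\gamma'$ with $(\kappa p^3c')'=0$.
\end{itemize}

For (1), test $Lw$ against $V\cdot\nu$, where $V$ is a smooth vector field of compact support. Up to negligible terms, $L(V\cdot\nu)=\Delta V\cdot\nu+2\sum\nabla V_i\cdot\nabla\nu_i$. This is bounded, apart from $\delta^{-1}$ times a combination of the inner functions $\nabla x_j\cdot\nabla\nu_i$. Near $\gamma$ we have $w=a\cdot\nu+o(1)$, so by \eqref{forces} these terms contribute nothing in the limit. Thus the integrals of $w_\infty L(V\cdot\nu)$ over the two sheets add up to zero. We can take $V$ tangent to one sheet with arbitrary normal part on the other, and (1) follows.

For (2), note that $a$ is tangent to $\gamma$. Given $\beta(s)$, test against
$$
v=\beta Z+\delta\beta'p^2\,y\cdot\nu,
$$
cut off at a fixed distance on the wings. The terms of order $\delta^{-1}$ in $Lv$ add up to $\delta^{-1}\beta'L_\Sigma Y=0$. What remains is
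$$
Lv=\beta''p\,L_\Sigma Q+\beta'G+O(\delta),
$$
where $G$ is inner and independent of $\beta$. Since $w_\infty=0$, the limit of $\delta^{-1}\int wLv$ gives
$$
\int c\,(\kappa p^3\beta''+m\beta')\,ds=0
$$
for all $\beta$ of compact support, with a smooth function $m$ independent of $w$. Apply this to $w=Z$, for which $c=1$. In that case it suffices that $\beta'$ be supported in an interval, since $v$ is a constant multiple of $Z$ at the ends of the interval and the boundary terms vanish. Hence $m=(\kappa p^3)'$, and (2) follows.

\smallskip
\emph{Step 2: the original sequence satisfies $\omega(x,r)\le Cr^{1/2}$.} If not, choose $(x,r)$ for which $\omega(x,r)/r^{1/2}$ is at least half its supremum. Then $r\to0$. Subtract the best $a\cdot\nu$, divide by $\omega(x,r)\ge\ve^{1/2}$, and dilate by $1/r$ about $x$. The new fields satisfy $\omega(0,1)=1$, $\omega(x',r')\le2r'^{1/2}$ and $|w|\le C(1+|x|)^{1/2}$.

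If $\ve/r$ stays away from zero, the limit is a Jacobi field on a Scherk surface, and Lemma \ref{cell}(c) contradicts $\omega(0,1)=1$. If $\ve/r\to0$, then by (1) the limit is harmonic with sublinear growth on each of two planes. It is thus constant on each, and we may subtract a fixed $a\cdot\nu$ to make it zero. In this limit $\kappa$ and $p$ are constant. By (2), $c$ is affine with sublinear growth, hence constant. Again $\omega(0,1)\to0$, a contradiction.

\smallskip
\emph{Step 3.} Apply Step 1 to the original sequence. By (1) and nondegeneracy or unique continuation, $w_\infty=0$. By (2), $c$ is constant on a closed curve, because $\kappa$ has a fixed sign. On an arc $c$ vanishes near the ends, hence everywhere. So $w-cZ\to0$ uniformly. In the closed case $\int wZ=0$ gives $c=0$. This contradicts $\sup|w|=1$. \qed
\end{pf}

\noindent{\bf Proof of Theorem \ref{desing}:}
Let $S$ have large order $j$. The constants in the elliptic estimates on $S$, and in the quadratic remainder of $H$ for normal graphs, are bounded by powers of $1/\ve$ whose exponents do not depend on $j$.

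If $\gamma$ is an arc, Lemma \ref{linear} and duality give a polynomially bounded right inverse of $L$ on $L^2$ of a slightly smaller piece. Cut off the error and the quadratic remainder outside a neighborhood of $\ov B$. Interior estimates and the contraction principle then give a graph over $S$, smaller than a high power of $\ve$, which is minimal near $\ov B$.

Let $\gamma$ be closed. Since $LZ=O(\ve^{j-2})$, Lemma \ref{linear} and the Fredholm alternative show that the problem
$$
Lw=f+\lambda Z,\qquad w|_{\po S}=0,\qquad \int wZ=0
$$
has a unique solution $(w,\lambda)$, with polynomial bounds. The contraction principle gives a graph $w_t$ with mean curvature $\lambda(t)Z$, depending smoothly and periodically on $t$. Both $w_t$ and $\po_tw_t$ are smaller than a high power of $\ve$. The derivative of the area in $t$ is therefore $\ve\lambda(t)(1+o(1))\int Z^2$. At a maximum of the area $\lambda(t)=0$, and the graph is minimal. \qed

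\vspace{.17in}
If two embedded surfaces in $B$ are transverse, their intersection curves are disjoint. Applying Theorem \ref{desing} to these curves one at a time, we obtain an embedded surface in $B$. We say that it \emph{desingularizes} the union.

\section{Extension of embedded surfaces}

\begin{thm}\label{extend}
Let $M$ be an embedded surface in $B_R$. Then there are embedded surfaces in $B_{2R}$ which converge smoothly to $M$ on $\ov B_{R/10^4}$.
\end{thm}

We first extend $M$ without regard to minimality. We then trade its mean curvature for many small catenoidal necks, each opening into a large disk. These disks cross everything. The work lies in ordering them so that Theorem \ref{desing} can absorb them one by one.

We use the spinor representation (see \cite{ks}). Let $X\colon\Omega\to\rth$ be an immersion of a compact oriented surface with no closed components. We assume that $X$ is smooth, or that it is $C^{1,1}$ and smooth up to each side of a smooth closed curve. By \cite{gn} there is a holomorphic immersion $z\colon\Omega\to\co$. For $\psi\in\co^2$ put
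$$
\Phi(\psi)=\big(\tfrac12(\psi_1^2-\psi_2^2),\ \tfrac i2(\psi_1^2+\psi_2^2),\ \psi_1\psi_2\big),\qquad \psi^*=(-\ov\psi_2,\ov\psi_1),
$$
and write $\Phi(\cdot,\cdot)$ for the associated bilinear map. Then $\Phi(\psi^*)=-\ov{\Phi(\psi)}$ and $2\Phi(\psi,\psi^*)=|\psi|^2\nu(\psi)$, where $\nu(\psi)$ is a real unit vector orthogonal to $\Phi(\psi)$. We have
$$
dX=\Real\big(\Phi(\psi)\,dz\big),\qquad \po_{\bar z}\psi=U\psi^*,
$$
where $U=|\psi|^2H/8$ is real. The spinor $\psi$ is defined up to sign, so all spinors are to be read as odd functions on a double cover. On these, $\po_{\bar z}$ has a right inverse $\CC$ whose kernel is the Cauchy kernel plus a smooth term. Since $U$ is H\"older on each side of a $C^{1,1/2}$ curve, $\psi$ is Lipschitz (see \cite{ve}).

Fix a bouquet of loops onto which each component of $\Omega$ retracts. For small $\ell$, suppose we are given disjoint \emph{cells} $Q_j$ of diameter $O(\ell)$, lying in a fixed compact set which misses the loops and $\po\Omega$. Suppose that $Q_j\supset2D_j$, where $D_j$ is a disk of radius $c\ell$. Choose points $p_j\in\frac12D_j$ and bounded constants $\sigma_j\in\co$, and put
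$$
u_j=\frac1\pi\int_{Q_j}U=O(\ell^2).
$$

\begin{lem}\label{necks}
For small $\ell$ there are a spinor $\tilde\psi$ with
\begin{equation}\label{close}
\|\tilde\psi-\psi\|_{C^{1/2}}\le C\ell^{1/2}
\end{equation}
and a conformal map $X_\ell\colon\Omega-\{p_j\}\to\rth$ which is minimal on the cells and wherever $X$ is minimal. Its spinor is $\tilde\psi$ outside the disks $D_j$. On $D_j$, with $\zeta=z-p_j$ and $a_j=\tilde\psi(p_j)$, its spinor is
\begin{equation}\label{pole}
a_j+\frac{u_ja_j^*}{\zeta}+\frac{\sigma_ju_j^3a_j}{\zeta^2}+O\big(|\zeta|+|u_j|^3/|\zeta|\big).
\end{equation}
If the points $p_j$ are then moved in a collection of cells of total area $o(1)$, the new $X_\ell$ can be chosen to differ from the old one by $o(\ell)$ outside the disks.
\end{lem}

\begin{pf}
Let $Kf=\CC(Uf^*)$, and let $\Per f$ be the list of real periods of $\Phi(f)\,dz$ on the loops. For $f,h\in C^{1/2}$ with $h$ holomorphic, put
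$$
\FF(f,h)=(f-Kf-h,\ \Per f).
$$
This vanishes at $(\psi,\psi-K\psi)$, and we claim that its derivative there is onto. It suffices to show that $f\mapsto(\po_{\bar z}f-Uf^*,\,d\Per(f))$ maps $W^{1,4}$ onto the product of $L^4$ with the space of periods. The range is closed. Let $(v,\lambda)$ annihilate it. Extended by zero beyond $\Omega$, the function $v$ solves the adjoint equation off the loops, so $v=0$ by Carleman's unique continuation theorem. Then $\lambda_i\cdot\Phi(\psi,f)=0$ on the $i$th loop for every $f$. Taking $f=\psi$ and $f=\psi^*$ gives $\lambda_i=0$, which proves the claim.

Let $\chi_j$ be a rescaled radial bump of integral $\pi$, supported in $c\ell/8<|\zeta|<c\ell/4$. Given $f$, let $a_j+a_j'\zeta$ be its $L^2$ projection to such polynomials on $|\zeta|<c\ell/8$. Put
$$
b_j=u_ja_j^*-\sigma_ju_j^3a_j',\qquad c_j=\sigma_ju_j^3a_j .
$$
Define $K_\ell f$ as $Kf$, but with $Uf^*$ replaced on $Q_j$ by $b_j\chi_j-c_j\po_z\chi_j$. The operators $K_\ell\colon L^4\to C^{1/2}$ are uniformly bounded.

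If $\|f\|_{C^{1/2}}\le1$, the change of density on $Q_j$ is bounded and has mean $O(\ell^{1/2})$. The Cauchy transform of its mean zero part has $C^{1/2}$ norm $O(\ell^{1/2})$. At distance $d\ge C\ell$ this transform is $O(\ell^3/d^2)$, with gradient $O(\ell^3/d^3)$. Summing over the cells, we find that the mean zero parts contribute $O(\ell\log(2+d/\ell))$ to an increment over a distance $d\ge\ell$, and $O(\ell^{1/2}d^{1/2})$ if $d\le\ell$. Hence $\|K_\ell-K\|\le C\ell^{1/2}$ on $C^{1/2}$.

Define $\FF_\ell$ with $K_\ell$ in place of $K$. By the claim and Newton iteration, every $(f,h)$ near $(\psi,\psi-K\psi)$ lies within $C\|\FF_\ell(f,h)\|$ of a zero of $\FF_\ell$. This gives $\tilde\psi$ and \eqref{close}.

The planar Cauchy transform of $b_j\chi_j-c_j\po_z\chi_j$ vanishes near $p_j$, and it equals $b_j/\zeta+c_j/\zeta^2$ for $|\zeta|\ge c\ell/4$. Subtracting it from $\tilde\psi$ leaves a holomorphic function $h_j=a_j+a_j'\zeta+\cdots$ on $D_j$. We replace $\tilde\psi$ on $D_j$ by $h_j+b_j/\zeta+c_j/\zeta^2$. The residue of $\Phi$ of this spinor is
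$$
2\Phi(a_j,b_j)+2\Phi(a_j',c_j)=2u_j\Phi(a_j,a_j^*),
$$
which is real. So all real periods vanish, and we obtain $X_\ell$. By \eqref{close}, $h_j$ oscillates by $O(\ell)$ on $D_j$, and Schwarz's lemma gives \eqref{pole}.

For the last statement, let $K'_\ell$ and $\FF'_\ell$ belong to the new points, and put $e=(K'_\ell-K_\ell)\tilde\psi$. On each altered cell the density of $e$ is bounded and has mean $O(\ell)$. So this density is $\operatorname{div}G+G'$, where $G$ and $G'$ are $O(\ell)$ and are supported on a set of area $o(1)$. By the Calder\'on--Zygmund inequality, $\|e\|_{L^4}=o(\ell)$. Since $e$ is holomorphic near the loops,
$$
\FF'_\ell(\tilde\psi+e,h)=\big(-K'_\ell e,\ \Per(\tilde\psi+e)\big)=o(\ell).
$$
Hence there is a new solution which satisfies \eqref{close} and differs from $\tilde\psi$ by $o(\ell)$ in $L^4$. Morrey's inequality holds uniformly on the complement of the $D_j$, because the disks $2D_j$ are disjoint. The statement follows. \qed
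\end{pf}

We read off the geometry from \eqref{pole}, omitting the index $j$ and assuming $u\ne0$. Put
$$
\tau=u|a|^2,\qquad \xi=\frac{|a|^2u^2}{2\zeta},\qquad k=\frac{2\sigma}{|a|^2},
$$
and identify $\nu(a)^\perp$ isometrically with $\co$ by $w\mapsto 2|a|^{-2}\Real(\Phi(a)w)$. We can prescribe $k$ up to $o(1)$. We keep $|k|\le1/99$ and discard the set $|\xi|>10$. Integration gives, on the rest of $D_j$ and for some point $x_j$,
\begin{equation}\label{shape}
X_\ell=x_j+\Big(\tfrac12|a|^2\zeta+\ov\xi-\tfrac13k^2\xi^3\Big)+\Big(\tau\log\frac{|\zeta|}{\ell}-\Real k\xi^2\Big)\nu(a)+O(\ell^2).
\end{equation}
By \eqref{pole} the relative error in the differential tends to zero. So near the \emph{waist} $|\zeta|=|u|$ the surface is a small catenoid. We call the part $|\zeta|\le|u|$ a \emph{flare}. A flare is embedded. Away from its waist it is close to a piece of Enneper's surface, which is a graph of slope less than $1/4$ whose boundary is at distance more than $9$ from $x_j$. Removing the flares leaves a surface which is $C^1$ close to $X$, except for half-catenoids of diameter $o(\ell)$. In particular, embedded parts of $X$ remain embedded.

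\vspace{.17in}
\noindent{\bf Proof of Theorem \ref{extend}:}
We take $R=1$.

\emph{Step 1: convex caps.} Extend $M$ by a collar to a smooth embedded surface with boundary on $\po B_4$. Take the loops in the minimal part. Apply Lemma \ref{necks} with $\sigma_j=0$ to the squares of a fine grid which meet the support of $U$ over $\ov B_3$. Discard the disks $|\zeta|<2|u_j|$ and the part of the surface outside $B_{2.9}$. We get an embedded minimal surface with finitely many small holes outside $B_1$. It continues minimally across the boundary of each hole, where after dilation it is close to a catenoid along a parallel circle.

Each hole can therefore be closed in a $C^{1,1}$ way by a perturbed spherical cap, keeping the surface embedded. The caps are tiny, so for a suitable choice of normal
\begin{equation}\label{convex}
(y-x)\cdot\nu(x)\ge|y-x|^2\qquad\text{for $x,y$ in one cap.}
\end{equation}
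Such caps still exist after a small perturbation of the surface.

\smallskip
\emph{Step 2: ordered flares.} We fill the holes which meet $\ov B_{5/2}$ one at a time. We maintain an immersed minimal surface, made of an embedded \emph{base} and an ordered list of flares, such that
\begin{itemize}
\item[($*$)] each flare misses $\ov B_{1/10^4}$ and the waists of all later flares.
\end{itemize}
These conditions are open. Close the next hole by a cap. By Lemma \ref{flex}(c) and a perturbation of the cap, we may assume that the cap is transverse to the existing flares. Orient the surface so that $U>0$ on the cap. Divide a round disk into cells of equal area and bounded shape, and carry them to the cap by a $C^1$ diffeomorphism. Apply Lemma \ref{necks} to these cells. All the $\tau_j$ are comparable to $\ell^2$, and $\tau_j/\tau_i\to1$ when the distance between the cells tends to zero. We put the new flares at the end of the list and check ($*$).

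If the tangent plane at the center of $D_j$ is at distance at least $10^{-3}$ from the origin, take $k=0$. Otherwise the origin projects to a point of this plane at distance between $0.99$ and $3$ from the point of tangency. Take $|k|=1/100$, with argument chosen so that the Enneper graph has height at least $0.009$ over that point. In both cases the flare misses $\ov B_{1/10^4}$.

Next we show that a new flare $i$ misses every other new waist $j$. Let $d=|X(p_j)-X(p_i)|\ge c\ell$ and $\nu_i=\nu(a_i)$. Up to $O(\ell^2)$, the vector $x_j-x_i$ is the integral of $\Real(\Phi(\tilde\psi)dz)$ along a path of length $O(d)$ which avoids the other disks. In particular $|x_j-x_i|=(1+o(1))d$. The smooth function $\Phi(a)\cdot\nu(a')$ vanishes for $a=a'$. So by \eqref{close}, along the path
$$
\big|\Phi(\tilde\psi)\cdot\nu_i-\Phi(\psi)\cdot\nu(\psi(p_i))\big|\le C\ell^{1/2}d^{1/2}.
$$
With \eqref{convex} this gives $(x_j-x_i)\cdot\nu_i\ge d^2-C\ell^{1/2}d^{3/2}\ge\frac12d^2-C\ell^2$. Measure heights from $x_i$ in the direction $\nu_i$. By \eqref{shape}, the waist $j$ has height at least
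$$
\tfrac12d^2-\tau_j\log(1/\ell)-C\ell^2 .
$$
At the same horizontal position the flare $i$ has $|\xi|\ge c\ell$, hence $|\zeta|\le C\ell^3$. Its height there is at most
$$
\tfrac14d^2-2\tau_i\log(1/\ell)+C\ell^2 .
$$
For small $\ell$ the first height exceeds the second. If $d\le\ell^{1/2}$ this is because $2\tau_i-\tau_j\ge c\ell^2$, and otherwise the term $d^2$ dominates.

It remains to keep the new waists off the old flares, whose number does not depend on $\ell$. First run the construction with $p_j$ at the center of $D_j$. By transversality, the cells within $\ell^{1/3}$ of an old flare have total area $o(1)$. In each of them, again by transversality, there is a point $p_j'\in\frac12D_j$ for which
$$
x_j+\Real\big(\Phi(a_j)(p_j'-p_j)\big)
$$
is at distance at least $c'\ell$ from all old flares. Move $p_j$ to $p'_j$. By the last statement of Lemma \ref{necks}, the old flares move by $o(\ell)$, and the new waist lies within $o(\ell)$ of the displayed point. So ($*$) holds.

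\smallskip
\emph{Step 3: absorbing the flares.} We now have a surface in $B_2$, made of an embedded base $S_0$ and flares $P_1,\dots,P_m$. Suppose that $S_0,P_1,\dots,P_{j-1}$ have been replaced by an embedded surface $S_{j-1}$, to which the remaining flares are attached. By ($*$), the intersection of $P_j$ with $S_{j-1}$, apart from the waist of $P_j$ itself, stays away from all remaining waists. By Lemma \ref{flex}(c) we may assume that it is transverse. It then consists of disjoint closed curves and arcs with endpoints outside $\ov B_2$. Theorem \ref{desing} removes them, by changes so small that ($*$) persists for the later flares. After $m$ steps the surface is embedded. All the changes on $\ov B_{1/10^4}$ were arbitrarily small. \qed

\section{Brownian motion on crossing surfaces}

Fix a ball $B$, and stop all processes on $\po B$.

\begin{Def}
An \emph{ordered family} is a list $P_0,\dots,P_k$ of pairwise transverse embedded surfaces in $B$. Its \emph{ordered motion} from a point $x$ is Brownian motion on the last $P_i$ which contains $x$, until it meets a later surface. From that point it continues by the same rule.
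\end{Def}

\begin{thm}\label{ordered}
For every ordered family there are embedded surfaces $S_n$ in $B$, converging to $\bigcup P_i$ as sets, with the following properties.
\begin{itemize}
\item[(a)] If $x_n\in S_n\cap\ov B$ and $x_n\to x$, then Brownian motion on $S_n$ from $x_n$ converges in law to the ordered motion from $x$.
\item[(b)] $S_n$ converges smoothly to $P_0$ away from the other surfaces.
\item[(c)] If the $P_i$ are planes, then away from their lines of intersection, the part of $S_n$ near each plane is a nonempty union of graphs over it.
\end{itemize}
\end{thm}

We use a simple compactness principle. Brownian motion on a minimal surface is a continuous martingale in $\rth$ whose covariance per unit time is at most the identity and has trace $2$. The laws of all such martingales in $\ov B$, stopped on $\po B$, form a compact set. Their mean exit times are uniformly bounded, so convergence in law implies convergence of the exit distributions. While such a martingale stays on a smooth minimal surface $P$, it is Brownian motion on $P$. Indeed, its normal quadratic variation vanishes, which forces its covariance to be the projection to the tangent plane.

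\begin{pf}
First consider a family of two surfaces $S,P$. Take $m$ generic translates $P^1,\dots,P^m$ of $P$ by vectors shorter than $1/m$. Then all crossings are transverse and there are finitely many triple points. Add the translates to $S$ one at a time, each time translating slightly to obtain transversality and then desingularizing. Call the result $S'$. We let the periods of the towers tend to zero, then let $m\to\infty$, and take a diagonal sequence. By the compactness principle, it suffices to show that a limit process cannot leave $P$.

Let $d$ be the distance to $P$ and fix $\eta>0$. Let $f\ge0$ be a smooth function which vanishes near $P$ and equals $1$ where $d\ge\eta$. Let $u$ be harmonic on $S'\cap B\cap\{d<\eta\}$ and equal to $f$ on the rest of $S'$. Its energy is at most that of $f$, which is bounded by a constant $C$ \emph{independent of $m$}.

Near a double point which is not a triple point, $S'$ is a tower. Apply the Poincar\'e inequality to each period of its core and integrate along the wings. This shows that the traces of $u$ on the four wings at distance $r$ from the curve differ by $O(r^{1/2})+o(1)$ in $L^2$. So, as the periods tend to zero, $u$ subconverges to a bounded function which lies in $H^1$ on $S$ and on each $P^l$, and whose two traces on $S\cap P^l$ agree. On some $P^l$ its energy is at most $C/m$. It vanishes on $P^l$ outside $B$, so its trace on $S\cap P^l$ is $O(m^{-1/2})$ in $L^2$. As $m\to\infty$, the restrictions to $S$ therefore subconverge to a function which is harmonic on $S\cap B\cap\{0<d<\eta\}$ and has zero trace on $S\cap P$. This function tends to zero at $S\cap P\cap B$.

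Suppose that a limit process leaves $P$. Then there are $\eta>0$, a smaller ball $B'$ and $c>0$ such that it passes from $P$ to $\{d>\eta\}$ inside $B'$ with probability greater than $c$. By the strong Markov property on $S'$, for every $\eta'<\eta$ the supremum of $u$ on $S'\cap B'\cap\{d=\eta'\}$ is eventually at least $c$. For small $\eta'$ this contradicts the previous paragraph. This proves (a) for two surfaces.

Now let $S_n$ be a sequence for $P_0,\dots,P_{k-1}$, translated slightly so as to be transverse to $P_k$. When the ordered motion of $P_0,\dots,P_{k-1}$ first meets $P_k$ in $B$, it continues for a positive time as Brownian motion on a single surface transverse to $P_k$. So it immediately visits both sides of $P_k$, and the hitting time is almost surely a continuous function of the path. Hence the ordered motion of $S_n,P_k$ converges to that of $P_0,\dots,P_k$. Apply the case of two surfaces to each pair $S_n,P_k$ and take a diagonal sequence. This is possible because, by compactness, (a) holds uniformly in the starting point. Properties (b) and (c) follow from the construction, since translates of a plane are disjoint. \qed
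\end{pf}

\section{Bounded harmonic functions}

Let $\HH(M,r)$ be the set of harmonic functions $u$ on $M\cap B_r$ with $|u|\le1$.

\begin{Def}
A surface $M$ has \emph{property $E(r,R,\eta)$} if for every $u\in\HH(M,r)$ there is a $v\in\HH(M,R)$ with $|u-v|\le\eta$ on $M\cap\ov B_{r/2}$.
\end{Def}

\begin{lem}\label{step}
Let $M$ be an embedded surface in $B_R$ which is transverse to $\po B_r$, where $r<R$, and let $\eta>0$. Then there are embedded surfaces in $B_R$ with property $E(r,R,\eta)$ which converge smoothly to $M$ on $\ov B_r$.
\end{lem}

This rests on the next lemma, which builds the memory described in the Introduction.

\begin{lem}\label{sort}
Let $M$, $r$ and $R$ be as above, let $A_1,\dots,A_k$ be disjoint compact arcs in $M\cap\po B_r$, and let $\eta>0$. Then there are an ordered family in $B_R$, which begins with $M$ and whose other members miss $\ov B_r$, and disjoint compact sets $K_i\subset\po B_R$, with the following property. The ordered motion started from normalized arclength on $A_i$ ends in $K_i$ with probability greater than $1-\eta$.
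\end{lem}

\begin{pf}
We call an event \emph{likely} if its probability can be made as close to $1$ as we wish by the choices made up to that point.

\smallskip
\emph{Step 1: the surface $N$.} Let $3d$ be the least distance between the arcs, and put
$$
O_i=\{x\in\ov B_{r+\theta}\mid \operatorname{dist}(x,A_i)\le d\}.
$$
For small $\theta$, Brownian motion on $M$ from $A_i$ is likely to reach $\po B_{r+\theta}$ before it has moved a distance $d$. Also, a plane which misses $B_r$ then meets at most one $O_i$.

Choose a convex polyhedron in $B_{r+\theta}$ which contains $\ov B_r$ in its interior, with the planes of its faces in general position with respect to $M$ and to each other. Label a plane $i$ if it meets $O_i$, and $0$ if it meets no $O_i$. Order the planes by increasing label. Their ordered motion from a point of $O_i$ stays on planes of label at least $i$, so it never meets $O_j$ for $j<i$.

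Let $N$ be a late member of the sequence given by Theorem \ref{ordered} for these planes, translated slightly so as to be transverse to $M$. Then $N$ misses $\ov B_r$, and
\begin{equation}\label{diode}
\text{Brownian motion on $N$ from $N\cap O_i$ is likely to avoid }\bigcup_{j<i}O_j,
\end{equation}
uniformly in the starting point. Brownian motion on $M$ from $A_i$ is likely to cross a face of the polyhedron inside $O_i$, away from the lines of intersection. By Theorem \ref{ordered}(c), it is likely to meet $N$ for the first time in the interior of $O_i$. The hitting distribution lies on the curves $M\cap N$ and has no atoms. So the hitting point is likely to lie in a finite union $E_i\subset N\cap\operatorname{Int}O_i$ of disjoint compact arcs.

Each component of $N$ separates the ball in which it is properly embedded. Let its normal point to the side containing $B_r$. Near $N$ we use coordinates $(z,h)$, where $z\in N$ and $h$ is the signed distance. A path from $A_i$ first approaches $N$ through $h>0$.

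\smallskip
\emph{Step 2: the family.} Let $Z_i$ be the part of $N$ in a closed ball slightly larger than $B_R$, with the interiors of the $O_j$, $j<i$, removed. By Lemma \ref{flex}(a) and compactness, there are Jacobi fields $J_{i1},\dots,J_{iq}$ on $N$ such that
$$
J_{ia}<0\ \text{ on }\bigcup_{j<i}E_j,\qquad\qquad m_i:=\max_aJ_{ia}\ge1\ \text{ on }Z_i .
$$
Choose $\rho>0$ so that each $J_{ia}$ oscillates by at most $1/(10q)$ on balls of radius $\rho$ in $N$. Fix an integer $\Lambda$ much larger than $R^2/\rho^2$.

For small $t>0$ put $t_i=t^{k+1-i}$. By Lemma \ref{flex}(b) there are minimal graphs
$$
P_{ila}:\quad h=2^{-l}t_i\big(J_{ia}(z)+o(1)\big),\qquad 0\le l\le\Lambda,\quad 1\le a\le q,
$$
where $o(1)\to0$ uniformly as $t\to0$. We call $i$ the \emph{group} and $l$ the \emph{level}. Small translations, absorbed in the $o(1)$, make these graphs transverse to each other and to $M$. List $M$ first, and then the groups $k,k-1,\dots,1$. Within a group, list the graphs by increasing level.

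\smallskip
\emph{Step 3: the motion from $A_i$.} Consider a Brownian path on $M$ which first meets $N$ in $E_i$. For small $t$ its first contact with the graphs occurs close to that point. There the groups $i'>i$ lie in $h<0$. The groups $j<i$ lie in $|h|\le Ct\,t_i$. So the path is caught on level $0$ of group $i$, at a point on or above all the graphs. From then on it stays within $o(1)$ of $N$. By the compactness principle of Section 4 it converges in law, as $t\to0$, to Brownian motion on $N$. By \eqref{diode}, $z$ is likely to stay in $Z_i$. Assume that it does.

The path cannot cross a later graph without moving onto it. So it always lies on or above all later graphs. While it is on a level $l<\Lambda$ of group $i$, this gives
\begin{equation}\label{height}
h\ge2^{-l-1}t_i\big(m_i(z)-o(1)\big)\ge2^{-\Lambda-1}t_i .
\end{equation}
In particular it cannot skip a level, or meet a group $j<i$, before it reaches level $\Lambda$. At the moment it enters level $l$ it lies on the highest graph of that level, so that
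$$
h=2^{-l}t_i\big(m_i(z)+o(1)\big).
$$
It visits each of the $q$ graphs of level $l$ at most once. As long as $z$ stays within $\rho$ of its position on entry, $2^lh/t_i$ therefore changes by at most $\frac1{10}+o(1)$, and $m_i$ changes by at most $\frac1{10}$. Since $m_i\ge1$, the path cannot enter level $l+1$ in that time. Thus each new level requires a displacement of at least $\rho/2$ in $\rth$, if $\rho$ was chosen small.

Increments of a martingale are orthogonal, so the expected number of successive displacements of this size in $B_R$ is at most $4R^2/\rho^2$. By the choice of $\Lambda$, the path is likely never to reach level $\Lambda$. By \eqref{height} it then ends in
$$
K_i=\{x\in\po B_R\mid 2^{-\Lambda-1}t_i\le h\le Ct_i\}.
$$
For small $t$ these sets are disjoint. \qed
\end{pf}

\noindent{\bf Proof of Lemma \ref{step}:}
For $x\in M\cap\ov B_{r/2}$, let $\mu_x$ be the harmonic measure of $M\cap B_r$. These measures have uniformly bounded, equicontinuous densities with respect to arclength. Choose short disjoint arcs $A_i$ covering most of $M\cap\po B_r$, so that $\sum\mu_x(A_i)>1-\eta/8$, and so that every $u\in\HH(M,r)$ satisfies
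$$
\Big|u(x)-\sum c_i\,\mu_x(A_i)\Big|<\eta/4,
$$
where $c_i\in[-1,1]$ is the mean of the boundary values of $u$ on $A_i$.

Apply Lemma \ref{sort} with a much smaller $\eta$. Take continuous functions $\varphi_i\colon\po B_R\to[0,1]$ with disjoint supports such that $\varphi_i=1$ on $K_i$. For the ordered motion from $x$, the expected final value of $\varphi=\sum c_i\varphi_i$ is within $\eta/2$ of $u(x)$.

Let $S_n$ be given by Theorem \ref{ordered} for this family. Then $S_n\to M$ smoothly on $\ov B_r$, so every sequence $u_n\in\HH(S_n,r)$ subconverges to some $u\in\HH(M,r)$. The harmonic function on $S_n\cap B_R$ with the corresponding boundary values $\varphi$ lies in $\HH(S_n,R)$. By Theorem \ref{ordered}(a) it is eventually within $\eta$ of $u_n$ on $\ov B_{r/2}$. Hence $S_n$ has property $E(r,R,\eta)$ for large $n$. \qed

\vspace{.17in}
\noindent{\bf Proof of Theorems \ref{main} and \ref{dense}:}
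Property $E$ is stable in the following sense. If $M$ has $E(r,R,\eta)$ and is transverse to $\po B_R$, then every surface close enough to $M$ on $\ov B_R$ has $E(r,R,2\eta)$. Indeed, $\HH(\cdot,r)$ is compact under such convergence, and the function $v$ can be approximated by a solution of a Dirichlet problem with continuous data, which persists.

Fix a properly embedded minimal surface and a large integer $n_0$. We construct embedded surfaces $M_n$ in $B_{2^n}$, for $n\ge n_0$, and radii $r_n$ with
$$
2^{n-2}<10^4r_n<2^{n-1}
$$
such that $M_n$ is transverse to $\po B_{r_n}$. Let $M_{n_0}$ be the given surface. Given $M_n$, Lemma \ref{step} provides $M_n'$, close to $M_n$ on $\ov B_{r_n}$, with property $E(r_n,2^n,4^{-n}/2)$. Choose $r_{n+1}$ so that $M_n'$ is transverse to $\po B_{r_{n+1}}$. Theorem \ref{extend} provides $M_{n+1}$, close to $M_n'$ on $\ov B_{r_{n+1}}$.

Every later change on $\ov B_{r_{n+1}}$ is as small as we like. We can therefore arrange that the $M_n$ converge smoothly on compact sets to a properly embedded minimal surface $M$ in $\rth$ which has $E(r_n,r_{n+1},4^{-n})$ for every $n\ge n_0$. We can also arrange that $M$ is as close as we like to the given surface on $B_{r_{n_0}}$.

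Let $u_n\in\HH(M,r_n)$. Choose successively $u_{m+1}\in\HH(M,r_{m+1})$ within $4^{-m}$ of $u_m$ on $\ov B_{r_m/2}$. These functions converge to a harmonic function $u$ on all of $M$, with $|u|\le1$, and $|u-u_n|\le2\cdot4^{-n}$ on $\ov B_{r_n/2}$. Take $u_n=x_i/r_n$. Then $r_nu$ is a bounded harmonic function within $2^{-n}$ of $x_i$ on $M\cap\ov B_{r_n/2}$. So each coordinate function is a locally uniform limit of bounded harmonic functions.

In particular, no component of $M$ is a plane. By the strong halfspace theorem \cite{hm}, two disjoint properly immersed minimal surfaces in $\rth$ are planes. Hence $M$ is connected. \qed

\end{document}
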